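\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\qq}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi_{\Gamma}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Arithmetic Groups and Continued Fractions]{Arithmetic Fuchsian Groups and the Metric\\ Theory of Continued Fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the approximation of real numbers by the cusps of a Fuchsian group of finite covolume. For the modular group, theorems of Erd\H{o}s and Vaaler show that Khintchine's law persists when the denominators are confined to an arbitrary set. We prove that a Fuchsian group has this property if and only if it is arithmetic. For every nonarithmetic group the law fails on a set of denominators whose series diverges almost as fast as possible. In particular, Erd\H{o}s's theorem on the denominators of convergents holds for the Rosen continued fraction of index $m$ exactly when $m$ is $3$, $4$ or $6$.
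\end{abstract}

\maketitle

\section{Introduction}

In all that follows $\Gamma$ is a lattice in $\SL_2(\R)$ in which the stabilizer of $\infty$ is $\{\pm u^n:n\in\Z\}$, where $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Every Fuchsian group of finite covolume with a marked cusp takes this form after conjugation. Let $P$ be the image in $\R/\Z$ of the finite points of the orbit $\Gamma\infty$. If $\beta=\gamma\infty=a/c$, where $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ is in $\Gamma$, then we call $h(\beta)=|c|$ the {\it height} of $\beta$. It does not depend on the choice of $\gamma$. We write $\HH$ for the set of heights and $\vp(q)$ for the number of points of $P$ with height $q$. For the modular group $P=\Q/\Z$, the height is the denominator, and $\vp$ is Euler's function $\phi$. We use $|\cdot|$ for both distance and Lebesgue measure in $\R$ and $\R/\Z$.

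By Shimizu's lemma a nonzero lower left entry in $\Gamma$ has absolute value at least $1$. Applied to $\gamma_1^{-1}\gamma_2$, this gives
\begin{equation}\label{sep}
|\beta_1-\beta_2|\ge h(\beta_1)^{-1}h(\beta_2)^{-1}
\end{equation}
for distinct points of $P$. In particular, only finitely many points have height below a given bound.

For a function $\psi:\HH\to[0,\infty)$ let $W(\psi)$ be the set of $\alpha$ in $\R/\Z$ such that
\begin{equation*}
|\alpha-\beta|<\frac{\psi(h(\beta))}{h(\beta)}
\end{equation*}
for infinitely many $\beta$ in $P$. The Borel--Cantelli lemma shows that $|W(\psi)|=0$ if
\begin{equation}\label{series}
\sum_{q\in\HH}\frac{\vp(q)\psi(q)}{q}
\end{equation}
converges. Patterson \cite{Pa} and Sullivan \cite{Su} proved that divergence implies $|W(\psi)|=1$ when $\psi$ is sufficiently regular, and Beresnevich, Dickinson and Velani \cite{BDV} reduced the hypothesis to monotonicity. These results hold for every $\Gamma$.

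For the modular group no regularity is needed. Erd\H{o}s \cite{Er} proved that if $\qq$ is a set of heights for which
\begin{equation}\label{eseries}
\sum_{q\in\qq}\frac{\vp(q)}{q^2}=\infty,
\end{equation}
then almost every real number has infinitely many convergents with denominator in $\qq$. Vaaler \cite{Va} treated all $\psi$ such that $q\psi(q)$ is bounded. Koukoulopoulos and Maynard \cite{KM} treated all $\psi$, and so proved the Duffin--Schaeffer conjecture. Haynes and Vaaler \cite{HV} approached the metric theory of continued fractions through the martingales obtained by ordering $\Q/\Z$ by height, and proposed an analogue of Erd\H{o}s's theorem for intermediate convergents. An ordering by height is available for every $\Gamma$. It is therefore natural to ask whether Erd\H{o}s's theorem, like Khintchine's, belongs to hyperbolic geometry, or whether it depends on arithmetic. Our main result answers this question. Recall that $\Gamma$ is {\it arithmetic} if one of its conjugates is commensurable with $\SL_2(\Z)$.

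\begin{theorem}\label{main}
The following statements are equivalent.
\begin{itemize}
\item[(i)] The group $\Gamma$ is arithmetic.
\item[(ii)] If $q\psi(q)$ is bounded and {\rm(\ref{series})} diverges, then $|W(\psi)|=1$.
\item[(iii)] If $\qq\subseteq\HH$ satisfies {\rm(\ref{eseries})}, then there exist a number $\tau$ and a set of $\alpha$ of positive measure for which
\begin{equation}\label{ineq}
|\alpha-\beta|<\tau h(\beta)^{-2},\qquad h(\beta)\in\qq,
\end{equation}
has infinitely many solutions $\beta$ in $P$.
\end{itemize}
\end{theorem}

\noindent Thus arithmeticity can be read from the approximation properties of almost all real numbers. The closest earlier characterization that we know is due to Geninska and Leuzinger \cite{GL}, who showed that a lattice with cusps is arithmetic if and only if its traces have the bounded clustering property.

We prove each half of Theorem \ref{main} in a stronger form. Sections 2 and 3 are devoted to the following result.

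\begin{theorem}\label{nonarith}
Assume that $\Gamma$ is not arithmetic, and let $\omega(T)$ be a positive function that tends to infinity. Then there is a set $\qq\subseteq\HH$ that satisfies {\rm(\ref{eseries})}, and also
\begin{equation}\label{fast}
\sum_{\substack{q\in\qq\\ q\le T}}\frac{\vp(q)}{q^2}\ge\frac{\log T}{\omega(T)}
\end{equation}
for arbitrarily large $T$, such that for almost all $\alpha$ and every $\tau$ the system {\rm(\ref{ineq})} has only finitely many solutions.
\end{theorem}

\noindent This is best possible. The sum over all heights $q\le T$ has order $\log T$, and we show at the end of Section 3 that the theorem is false for bounded $\omega$. The set $\qq$ is defined by a lower bound for the size of $q$ at a second place of the field generated by the entries of $\Gamma$. Informally, the logarithm of this size behaves like a random walk along the approximations to $\alpha$. The visits to $\qq$ then occur in long runs, and their expected number can be large although most points make no visit at all.

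In Sections 4 and 5 we turn to arithmetic groups. We call $\Gamma$ a {\it congruence group} if one of its conjugates contains a principal congruence subgroup of $\SL_2(\Z)$.

\begin{theorem}\label{arith}
Assume that $\Gamma$ is arithmetic. Then there exist $\eta>0$ and a set $\E\subseteq\HH$, with
\begin{equation}\label{small}
\sum_{\substack{q\in\E\\ q\le T}}\vp(q)\ll T^{2-\eta},
\end{equation}
such that $|W(\psi)|=1$ for every bounded $\psi$ for which the part of {\rm(\ref{series})} with $q\notin\E$ diverges. If $\Gamma$ is a congruence group then $\E$ may be taken to be empty.
\end{theorem}

\noindent For congruence groups this follows quickly from the quantitative Duffin--Schaeffer theorem of Aistleitner, Borda and Hauke \cite{ABH}. The work lies in the other arithmetic groups, where the fractions in an orbit are not described by congruences.

We record two consequences. The first concerns the Duffin--Schaeffer problem, in which $\psi$ need not decay.

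\begin{corollary}\label{maximal}
Assume that $\Gamma$ is not properly contained in another lattice. Then the divergence of {\rm(\ref{series})} implies $|W(\psi)|=1$ for all bounded $\psi$ if and only if $\Gamma$ is arithmetic.
\end{corollary}

For an integer $m\ge3$ the Hecke group $G_m$ is generated by $z\mapsto-1/z$ and $z\mapsto z+\lambda_m$, where $\lambda_m=2\cos(\pi/m)$. Rosen \cite{Ro} introduced a continued fraction whose convergents lie in $G_m\infty$. Let $\varphi_m(q)$ count the points of this orbit, modulo $\lambda_m$, that have denominator $q$.

\begin{corollary}\label{rosen}
The following assertion is true if $m$ is $3$, $4$ or $6$, and false for all other $m$: whenever $\sum_{q\in\qq}\varphi_m(q)q^{-2}$ diverges, almost every real number has infinitely many Rosen convergents of index $m$ with denominator in $\qq$.
\end{corollary}

\section{A Second Length Function}

We write $\dist$ for hyperbolic distance in the upper half plane and $\|\cdot\|$ for the Euclidean operator norm. Put
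\begin{equation*}
D(\gamma)=\dist(i,\gamma i)=2\log\|\gamma\|\quad\text{and}\quad\Gamma_t=\{\gamma\in\Gamma:D(\gamma)\le t\}.
\end{equation*}
A hyperbolic disc of radius $r$ contains $\gamma i$ for at most $\#\Gamma_{2r}$ elements $\gamma$. We use three classical facts. First, $\#\Gamma_t\asymp e^t$ for $t\ge0$ (see \cite{EM}). Second, for almost all real $x$, every geodesic ray that ends at $x$ is equidistributed in the unit tangent bundle of the quotient surface. This follows from the ergodicity of the geodesic flow \cite{Ho}, because rays with a common endpoint are asymptotic. Third, if $(\tr\gamma)^2$ is a rational integer for all $\gamma$ in $\Gamma$, then $\Gamma$ is arithmetic. This is a special case of Takeuchi's criterion \cite{Ta}.

In this section and the next we assume that $\Gamma$ is not arithmetic. Fix $\gamma_0$ in $\Gamma$ whose trace $\xi$ satisfies $\xi^2\notin\Z$. The field $k$ generated by the entries of the matrices in $\Gamma$ is finitely generated. We choose an embedding $\sigma$ of $k$ into a local field $L$ as follows.
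\begin{itemize}
\item[(a)] If $\xi^2$ is irrational, let $L=\C$ and choose $\sigma$ so that $\sigma(\xi^2)\ne\xi^2$.
\item[(b)] If $\xi^2$ is rational, let $p$ be a prime that divides its denominator, and let $\sigma$ embed $k$ into a finite extension $L$ of $\Q_p$. This is possible because $\Q_p$ has infinite transcendence degree over $\Q$.
\end{itemize}
We give $L^2$ the Hermitian norm in case (a) and the maximum norm in case (b). Using the associated operator norm we define
\begin{equation*}
\ell(\gamma)=\log\|\sigma(\gamma)\|.
\end{equation*}
The functions $D$ and $\ell$ are nonnegative and subadditive. Until the end of Section 3, implied constants depend only on $\Gamma$ and $\sigma$.

Our first lemma prevents cancellation in a product at both places at once. It is an elementary instance of a device of Abels, Margulis and Soifer \cite{AMS}.

\begin{lemma}\label{bridge}
There is a finite set $\cS\subseteq\Gamma$ with the following property. If $A_1,A_2$ are $2\times2$ matrices over $\R$, and $A_1',A_2'$ are $2\times 2$ matrices over $L$, then some $f$ in $\cS$ satisfies both
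\begin{equation*}
\|A_1fA_2\|\gg\|A_1\|\,\|A_2\|\quad\text{and}\quad\|A_1'\sigma(f)A_2'\|\gg\|A_1'\|\,\|A_2'\|.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that the four matrices have norm $1$. By compactness it suffices to find, for each such quadruple, some $f$ in $\Gamma$ for which neither product is zero. Write $u=I+U$, and let $v=I+V$ be a conjugate of $u$ in $\Gamma$ that does not fix $\infty$. The nilpotent matrices $U$ and $V$ have distinct kernels, so $I,U,V,UV$ are linearly independent. Their images under $\sigma$ are then independent over $L$. Since
\begin{equation*}
u^mv^n=I+mU+nV+mnUV,
\end{equation*}
the choice $f=u^mv^n$ makes each of the two products a nonzero polynomial in $m$ and $n$. There is an integer point at which neither polynomial vanishes.
\end{proof}

The next lemma is a weak form of length spectrum rigidity. It is the only point at which the special choice of $\sigma$ is used.

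\begin{lemma}\label{pair}
For every $C>0$ there exist $g_1$ and $g_2$ in $\Gamma$ such that
\begin{equation*}
D(g_2)\le D(g_1)-C\quad\text{and}\quad\ell(g_2)\ge\ell(g_1)+C.
\end{equation*}
\end{lemma}

\begin{proof}
In case (b) the matrix $\sigma(\gamma_0)$ has an eigenvalue of absolute value greater than $1$, while $\ell(u^n)=0$ for all $n$. We let $g_2$ be a high power of $\gamma_0$ and then let $g_1$ be a high power of $u$.

In case (a) we have $\ell(u^n)=\frac12D(u^n)$, and $D(u^n)$ tends to infinity in bounded steps. If $\ell(\gamma)-\frac12D(\gamma)$ is unbounded above, take $g_2=\gamma$ with this difference large, and let $g_1$ be the first power of $u$ with $D(g_1)\ge D(\gamma)+C$. If it is unbounded below, take $g_1=\gamma$ with the difference large and negative, and let $g_2$ be the last power of $u$ with $D(g_2)\le D(\gamma)-C$. It remains to show that $\ell-\frac12D$ cannot be bounded.

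Suppose that it is bounded. By passing to powers we see that $\gamma$ and $\sigma(\gamma)$ have the same spectral radius for every $\gamma$. A matrix in $\SL_2(\C)$ with trace $z$ and spectral radius $r$ satisfies $|z-2|+|z+2|=2(r+r^{-1})$. The lower left entry $c$ of $\gamma_0$ is not zero, as $\xi^2\neq4$, and $\gamma_0u^n$ has trace $\xi+nc$. Put $z_n=\sigma(\xi+nc)$. For large $n$ we obtain
\begin{equation}\label{chain}
2|c|\bigl(n+\xi/c\bigr)=|z_n-2|+|z_n+2|\ge2|z_n|\ge2|\sigma(c)|\bigl(n+\re\sigma(\xi/c)\bigr).
\end{equation}
In each of the two inequalities the difference between the sides tends to $0$. Hence $|\sigma(c)|=|c|$ and $\re\sigma(\xi/c)=\xi/c$, and then equality holds throughout (\ref{chain}). Equality in the second inequality gives $\sigma(\xi/c)=\xi/c$. Equality in the first shows that $z_n$ is real, so that $\sigma(c)=\pm c$. Therefore $\sigma(\xi^2)=\xi^2$, contrary to the choice of $\sigma$.
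\end{proof}

We describe the distribution of $\ell$ on $\Gamma_t$ by the function
\begin{equation*}
p_t(z)=e^{-t}\,\#\{\gamma\in\Gamma_t:\ell(\gamma)\ge z\}.
\end{equation*}
We now show that this distribution has no abrupt upper edge. The proof exchanges one block of a long word for another, in the manner of Kesten's pattern theorem \cite{Ke}.

\begin{lemma}\label{boost}
For positive $\eps$ and $C$ there exist positive $\eps'$ and $t_0$ such that, for all $t\ge t_0$ and all real $z$,
\begin{equation*}
p_t(z)\ge\eps\quad\text{implies}\quad p_{t-C}(z+C)\ge\eps'.
\end{equation*}
\end{lemma}

\begin{proof}
Apply Lemma \ref{pair} with $C+C_0$ in place of $C$, where $C_0$ is a large constant that depends only on $\Gamma$ and $\sigma$. Call a unit speed ray from $i$ {\it good} if there exist $g_0$ in $\Gamma$ and times $t_1\le t_2\le K$ at which the ray is within distance $1$ of $g_0i$ and of $g_0g_1i$, respectively. An equidistributed ray passes arbitrarily near to translates of the unit vector at $i$ that points toward $g_1i$, so it is good once $K$ is large. Thus the angular measure $\theta_K$ of the rays that are not good tends to $0$ as $K\to\infty$.

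Inside the disc of radius $t+1$ about $i$, the rays that are not good sweep out an area $O(\theta_Ke^t)$. The unit discs about the points $\gamma i$ have bounded overlap. We can therefore fix $K$ and $t_0$ so that, if $t\ge t_0$, all but $\frac12\eps e^t$ of the elements $\gamma$ in $\Gamma_t$ have $\gamma i$ within distance $1$ of a good ray at some time $t_3$ with $K\le t_3\le t+1$. Write such an element as $\gamma=g_0g_1g_3$. Then $D(g_0)\le K+1$ and
\begin{equation*}
D(g_0)+D(g_1)+D(g_3)\le(t_1+1)+(t_2-t_1+2)+(t_3-t_2+2)\le t+6.
\end{equation*}
By two applications of Lemma \ref{bridge} there are $f$ and $f'$ in $\cS$ such that $\gamma^*=g_0fg_2f'g_3$ satisfies
\begin{equation*}
\ell(\gamma^*)\ge\ell(g_0)+\ell(g_2)+\ell(g_3)-O(1)\ge\ell(\gamma)+C.
\end{equation*}
We also have
\begin{equation*}
D(\gamma^*)\le D(g_0)+D(g_2)+D(g_3)+O(1)\le t-C.
\end{equation*}
Finally, $\gamma^*\gamma^{-1}=g_0fg_2f'g_1^{-1}g_0^{-1}$ lies in a finite set that does not depend on $t$ or $z$. The size of this set bounds the fibers of the map $\gamma\mapsto\gamma^*$. If $p_t(z)\ge\eps$, then the map is defined on at least $\frac12\eps e^t$ elements with $\ell(\gamma)\ge z$, and the lemma follows.
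\end{proof}

Each height $q$ belongs to $k$, and so $\sigma(q)$ is defined. We write $E_{11}$ and $E_{22}$ for the two diagonal matrix units.

\begin{lemma}\label{heights}
For positive $\eps$ and $C$ there exist positive $\eps''$ and $t_0$ with the following property. If $t\ge t_0$ and $p_t(z)\ge\eps$, then at least $\eps''e^t$ points $\beta$ in $P$ satisfy
\begin{equation*}
h(\beta)^2\le e^{t-C}\quad\text{and}\quad\log|\sigma(h(\beta))|\ge z+C.
\end{equation*}
\end{lemma}

\begin{proof}
Given $\gamma$ in $\Gamma$, we apply Lemma \ref{bridge} twice to the product $E_{22}f\gamma f'E_{11}$. This provides $f$ and $f'$ in $\cS$ such that $f\gamma f'=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ has
\begin{equation*}
|c|\asymp\|\gamma\|\quad\text{and}\quad|\sigma(c)|\gg\|\sigma(\gamma)\|.
\end{equation*}
In particular $a/c$ and $d/c$ are bounded. The matrices that determine the same point $\beta=a/c$ of $P$ are $\pm u^mf\gamma f'u^n$, and for these the two ratios are $a/c+m$ and $d/c+n$. Hence the map $\gamma\mapsto\beta$ has fibers of bounded size. The result now follows from Lemma \ref{boost}, with $C$ increased by a suitable constant.
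\end{proof}

\section{Sets of Heights That Are Rarely Visited}

For $\gamma$ in $\Gamma$ with bottom row $(c,d)$ we define
\begin{equation*}
\rho(\gamma)=\log(c^2+d^2)=2\log\|E_{22}\gamma\|\quad\text{and}\quad\lambda(\gamma)=\log\|E_{22}\sigma(\gamma)\|.
\end{equation*}
Then $\im\gamma i=e^{-\rho(\gamma)}$ and $\lambda(\gamma)\le\ell(\gamma)$. The {\it shadow} $J(\gamma)$ is the open interval with center $\re\gamma i$ and radius $e^{-\rho(\gamma)}$. Clearly
\begin{equation}\label{near}
\dist\bigl(\gamma i,\,x+ie^{-\rho(\gamma)}\bigr)\le1\quad\text{for all } x\in J(\gamma).
\end{equation}
Replacing $\gamma$ by $u\gamma$ preserves $\rho$ and $\lambda$ and translates the shadow by $1$. A union of shadows defined by conditions on $\rho$ and $\lambda$ is therefore periodic, and its measure is understood in $\R/\Z$. We use the Hardy--Littlewood maximal inequality in the following form: if $E$ and $E'$ are periodic, and each point of $E'$ lies in an interval in which $E$ has relative measure at least $\theta$, then $|E'|\ll\theta^{-1}|E|$.

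\begin{lemma}\label{shadow}
There is a constant $B\ge1$ with the following property. Let $g\in\Gamma$, $s\ge0$ and $0<\delta\le1$, and suppose that $p_s(y)\ge\delta$. Then the interval with center $\re gi$ and radius $Be^{-\rho(g)}$ contains a set of measure at least $B^{-1}\delta e^{-\rho(g)}$ which is a union of shadows $J(\gamma)$ with
\begin{equation*}
\lambda(\gamma)\ge\lambda(g)+y-B\quad\text{and}\quad 2\log\delta-B\le\rho(\gamma)-\rho(g)-s\le B.
\end{equation*}
\end{lemma}

\begin{proof}
For each integer $j$ with $0\le j\le s$ let $n_j$ count the elements $g'$ such that $\ell(g')\ge y$ and $s-j-1<D(g')\le s-j$. As $\sum n_j\ge\delta e^s$, there is an index $j$ for which $n_j\ge\frac13\delta e^{s-j/2}$. Since $n_j\ll e^{s-j}$, it satisfies $j\le-2\log\delta+O(1)$.

For each of these $n_j$ elements $g'$, Lemma \ref{bridge} provides $f$ in $\cS$ such that $\gamma=gfg'$ has
\begin{equation*}
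\rho(\gamma)=\rho(g)+s-j+O(1)\quad\text{and}\quad\lambda(\gamma)\ge\lambda(g)+y-O(1).
\end{equation*}
At least $n_j/\#\cS$ distinct elements $\gamma$ arise. The formula for hyperbolic distance gives
\begin{equation*}
|\gamma i-gi|=2e^{-(\rho(\gamma)+\rho(g))/2}\sinh\tfrac12D(fg')\ll e^{-\rho(g)},
\end{equation*}
so their shadows lie in the required interval. If $x$ belongs to one of these shadows, then by (\ref{near}) the point $\gamma i$ is at bounded distance from $x+ie^{-\rho(g)-s+j}$. Hence the shadows have bounded overlap, and the measure of their union is
\begin{equation*}
\gg n_je^{-\rho(g)-s+j}\gg\delta e^{-\rho(g)}.\qedhere
\end{equation*}
\end{proof}

Let $\delta_0$ be the smaller of $1$ and $\inf_{t\ge0}p_t(0)$. This is positive because $\ell\ge0$. For $\qq\subseteq\HH$ let $U(\qq,\tau)$ be the set of $\alpha$ in $\R/\Z$ for which (\ref{ineq}) has at least one solution. The next result is a finite version of Theorem \ref{nonarith}. Its proof is modeled on the maximal inequalities of L\'evy and Ottaviani for sums of independent random variables. A point that makes an early visit to $\qq$ has conditional probability $\gg\delta$ of ending in a set whose measure is only $O(\delta^2)$.

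\begin{theorem}\label{finite}
For each $\delta$ with $0<\delta\le\delta_0$ there exists $\kappa>0$ such that the following holds for all sufficiently large integers $N$. There is a set $\qq\subseteq\HH\cap[1,e^N]$ for which
\begin{equation*}
\sum_{q\in\qq}\frac{\vp(q)}{q^2}\ge\kappa N,\quad\text{and}\quad|U(\qq,\tau)|\ll\tau\delta\quad\text{for all }\tau\ge1.
\end{equation*}
\end{theorem}

\begin{proof}
Define two quantiles of $\ell$ on $\Gamma_t$ by
\begin{equation*}
y_t=\max\{z:p_t(z)\ge\delta\}\quad\text{and}\quad w_t=\max\{z:p_t(z)\ge\delta^2\}.
\end{equation*}
Fewer than $\delta e^t$ elements of $\Gamma_t$ have $\ell>y_t$, and fewer than $\delta^2e^t$ have $\ell>w_t$. Let $\T$ be the set of integers in $[N/3,2N/3]$. For $t$ in $\T$ put $z_t=w_t+y_{N-t}$, and let $z$ be a median of the numbers $\max\{z_t,z_{N-t}\}$. Set
\begin{equation*}
\T_1=\bigl\{t\in\T:\max\{z_t,z_{N-t}\}\le z\bigr\}\quad\text{and}\quad\T_2=\{t\in\T:z_t\ge z\}.
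\end{equation*}
These contain at least one half and one quarter of $\T$, respectively. So for large $N$ we have $\#\T_1\ge N/7$ and $\#\T_2\ge N/13$.

Let $t$ be in $\T_1$, and suppose that $g\in\Gamma_t$ and $g'\in\Gamma_{N-t}$ satisfy $\ell(g)+\ell(g')>z$. Then $\ell(g)>w_t$, or $\ell(g')>w_{N-t}$, or else both $\ell(g)>y_t$ and $\ell(g')>y_{N-t}$. Therefore
\begin{equation}\label{pairs}
\#\bigl\{(g,g')\in\Gamma_t\times\Gamma_{N-t}:\ell(g)+\ell(g')>z\bigr\}\ll\delta^2e^N\quad\text{for } t\in\T_1.
\end{equation}

We convert this into a bound for a union of shadows. Fix an integer $R\ge2$ such that the open disc of radius $R-1$ about $i$ projects onto more than $99/100$ of the area of the quotient surface. Let $Z_N$ be the set of $x$ in $[0,1)$ such that
\begin{equation*}
\dist(x+ie^{-n},\Gamma i)>R
\end{equation*}
for more than $N/50$ of the integers $n$ in $[0,N]$. For each such $n$ the vertical ray over $x$ avoids the projected disc during the time interval $[n,n+1]$. Since almost all of these rays are equidistributed, $|Z_N|\to0$. Put $M=N-4R$, and define
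\begin{align*}
E&=\bigcup\bigl\{J(\gamma):\lambda(\gamma)>z\ \text{and}\ M-2B+2\log\delta_0\le\rho(\gamma)\le M\bigr\},\\
E'&=\bigcup\bigl\{J(\gamma):\lambda(\gamma)>z+B\ \text{and}\ \rho(\gamma)\le M-B\bigr\}.
\end{align*}
Suppose that a point $x$ of $[0,1)\setminus Z_N$ lies in one of the shadows $J(\gamma)$ that make up $E$. For at least $N/10$ values of $t$ in $\T_1$ there is an element $g$ such that $gi$ is within distance $R$ of $x+ie^{-(t-2R)}$. Write $\gamma=gg'$. By (\ref{near}) and the triangle inequality, for large $N$,
\begin{equation*}
D(g)\le1+(t-2R)+R\le t\quad\text{and}\quad D(g')\le R+(M-t+2R)+1\le N-t.
\end{equation*}
Moreover $\ell(g)+\ell(g')\ge\lambda(\gamma)>z$. Thus for each of these $t$ the point $x$ lies in a shadow $J(gg')$ of length $O(e^{-N})$, where $(g,g')$ is counted in (\ref{pairs}). Summing over $t$ we get
\begin{equation*}
\frac N{10}\bigl(|E|-|Z_N|\bigr)\ll N\delta^2,
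\end{equation*}
and so $|E|\ll\delta^2$ when $N$ is large.

If $J(g)$ is one of the shadows that make up $E'$, we apply Lemma \ref{shadow} with $s=M-B-\rho(g)$, with $y=0$, and with $\delta_0$ in place of $\delta$. It shows that $J(g)$ lies in an interval in which $E$ has relative measure $\gg1$. The maximal inequality yields
\begin{equation}\label{Eprime}
|E'|\ll|E|\ll\delta^2.
\end{equation}

We can now define the set of heights. Let $C=4R+2B+1$, and put
\begin{equation*}
\qq_t=\bigl\{q\in\HH:q^2\le e^{t-C}\ \text{and}\ \log|\sigma(q)|\ge w_t+C\bigr\},\qquad\qq=\bigcup_{t\in\T_2}\qq_t.
\end{equation*}
As $p_t(w_t)\ge\delta^2$, Lemma \ref{heights} shows that $\sum_{q\in\qq_t}\vp(q)\ge\eps''e^t$ for large $N$, where $\eps''$ does not depend on $N$. For each $q$ the sum of $e^{-t}$ over the integers $t$ with $q\in\qq_t$ is $O(q^{-2})$. Hence
\begin{equation*}
\sum_{q\in\qq}\frac{\vp(q)}{q^2}\gg\sum_{t\in\T_2}e^{-t}\sum_{q\in\qq_t}\vp(q)\ge\frac{\eps''N}{13}.
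\end{equation*}
This is the first assertion.

For the second, let $\beta$ have height $q$ in $\qq_t$, where $t\in\T_2$. Choose $g$ with $g\infty=\beta$. After multiplying on the right by a power of $u$ we may assume that its bottom row has $|d|\le|c|=q$. Then
\begin{equation*}
q^2\le e^{\rho(g)}\le2q^2,\qquad|gi-\beta|\le q^{-2},\qquad\lambda(g)\ge w_t+C.
\end{equation*}
Apply Lemma \ref{shadow} with $s=N-t$ and $y=y_{N-t}$. The resulting elements $\gamma$ satisfy
\begin{equation*}
\lambda(\gamma)\ge z_t+C-B>z+B\quad\text{and}\quad\rho(\gamma)\le N-C+1+B=M-B,
\end{equation*}
so their shadows are contained in $E'$. It follows that $E'$ has relative measure $\gg\delta/\tau$ in the interval with center $\beta$ and radius $(B+1)\tau q^{-2}$. These intervals cover $U(\qq,\tau)$. By the maximal inequality and (\ref{Eprime}) we conclude that $|U(\qq,\tau)|\ll\tau\delta^{-1}|E'|\ll\tau\delta$.
\end{proof}

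\begin{proof}[Proof of Theorem \ref{nonarith}]
For $j=1,2,\dots$ apply Theorem \ref{finite} with $\delta=2^{-j}\delta_0$, and let $\kappa_j$ be the resulting constant. Choose an admissible $N_j\ge j$ so large that $\kappa_jN_j\ge j$ and $\kappa_j\omega(e^{N_j})\ge1$. Let $\qq^{(j)}$ be the corresponding finite set, and let $\qq$ be the union of these sets. Then (\ref{eseries}) holds, and (\ref{fast}) holds at each $T=e^{N_j}$. For every positive integer $\tau$ the series $\sum_j|U(\qq^{(j)},\tau)|$ converges. So almost every $\alpha$ lies in only finitely many of the sets $U(\qq^{(j)},\tau)$, and for such $\alpha$ the system (\ref{ineq}) has only finitely many solutions.
\end{proof}

We now verify that $\omega$ cannot be bounded. By (\ref{sep}), for each $\alpha$ and $X$ there are at most nine points $\beta$ with $X\le h(\beta)<2X$ and $|\alpha-\beta|<h(\beta)^{-2}$. Integrating over $\alpha$, we find that for every $\qq\subseteq\HH$ and $2\le T_0<T$,
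\begin{equation*}
\sum_{\substack{q\in\qq\\T_0<q\le T}}\frac{\vp(q)}{q^2}\ll\bigl|U(\qq\cap(T_0,\infty),1)\bigr|\log T.
\end{equation*}
If (\ref{fast}) holds for arbitrarily large $T$ with $\omega$ bounded, then the measure on the right is bounded below independently of $T_0$. Thus (\ref{ineq}), with $\tau=1$, has infinitely many solutions on a set of positive measure.

\section{Farey Fractions in a Single Orbit}

Write $\Lambda=\SL_2(\Z)$, and let $\Lambda(k)$ be the principal congruence subgroup of level $k$. In this section $\Delta$ is a normal subgroup of finite index in $\Lambda$ that contains $-I$, and implied constants depend only on $\Delta$. We put $\Delta(k)=\Delta\cap\Lambda(k)$. There are only finitely many groups between $\Delta$ and $\Lambda$, so there is a positive integer $m$ such that
\begin{equation*}
\overline\Delta=\Delta\Lambda(m)=\Delta\Lambda(km)\quad\text{for all }k\ge1.
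\end{equation*}
Let $\mathcal O$ be an orbit of $\Delta$ on the primitive column vectors in $\Z^2$. The set $\overline{\mathcal O}=\overline\Delta\mathcal O$ is a union of finitely many orbits, say $r$, which are permuted transitively by $\overline\Delta/\Delta$. We compare the two sets by means of the function
\begin{equation*}
F_{\mathcal O}=\mathbf 1_{\mathcal O}-r^{-1}\mathbf 1_{\overline{\mathcal O}}
\end{equation*}
on $\Z^2$. There are finitely many such functions, and composition with an element of $\Lambda$ permutes them. Since $\Lambda(km)/\Delta(km)$ is isomorphic to $\overline\Delta/\Delta$, we have
\begin{equation}\label{meanzero}
\sum_{\gamma\in\Lambda(km)/\Delta(km)}F_{\mathcal O}(\gamma v)=0
\end{equation}
for all $v$ in $\Z^2$ and all $k\ge1$.

We require a mixing estimate that is uniform in $k$. Bourgain and Varj\'u \cite{BV} proved that the Cayley graphs of the groups $\Delta/\Delta(k)$, with respect to a fixed finite generating set of $\Delta$, form a family of expanders. By \cite[Theorem 1.2]{BGS} the least positive point of the Laplace spectrum for $\Delta(k)$ is then bounded away from $0$. The standard bounds for matrix coefficients (see \cite{Ra}) now give a constant $\nu$, with $0<\nu<1$, such that
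\begin{equation}\label{mix}
\int\Theta(xg)\Theta'(x)\,dx=V_k^{-1}\int\Theta\int\Theta'+O\bigl(\|g\|^{-\nu}S(\Theta)S(\Theta')\bigr)
\end{equation}
for all $k$, all $g$ in $\SL_2(\R)$, and all smooth compactly supported functions $\Theta$ and $\Theta'$ on $\Delta(k)\backslash\SL_2(\R)$. Here the integrals are taken with respect to a fixed Haar measure on $\SL_2(\R)$, the number $V_k$ is the volume of the quotient, and $S$ is an $L^2$ Sobolev norm of fixed order.

The next proof follows the familiar route from mixing to counting, as in \cite{EM}.

\begin{lemma}\label{count}
There exists $\eta_0$, with $0<\eta_0<1$, such that
\begin{equation*}
\sum_{\substack{v\in\Omega\cap\Z^2\\ v\equiv v_0\ (\mathrm{mod}\ k)}}F_{\mathcal O}(v)\ll k^3Y^{2-\eta_0}
\end{equation*}
for all orbits $\mathcal O$, all $k\ge1$, $v_0\in\Z^2$ and $Y\ge1$, and all convex sets $\Omega\subseteq[-Y,Y]^2$.
\end{lemma}

\begin{proof}
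Let $F$ be the product of $F_{\mathcal O}$ and the characteristic function of the residue class. Let $e_1,e_2$ be the standard basis and put $s(g)=\langle ge_1,ge_2\rangle/|ge_1|^2$, so that $s(gu^n)=s(g)+n$. Define
\begin{equation*}
\Phi(g)=\max\{0,1-|s(g)|\}\quad\text{if }ge_1\in\Omega\text{ and }|ge_1|\ge\tfrac12,
\end{equation*}
and $\Phi(g)=0$ otherwise. The integer translates of $\max\{0,1-|s|\}$ sum to $1$, and so the sum in the lemma equals $\sum_{\gamma\in\Lambda}F(\gamma e_1)\Phi(\gamma)$. On the support of $\Phi$ we have $\|g\|\asymp|ge_1|\ll Y$.

For small $\eps$ let $\chi$ be a standard smooth nonnegative bump function of integral $1$, supported within $\eps$ of the identity. Put
\begin{equation*}
\widetilde\Phi(g)=\iint\chi(x)\chi(y)\Phi(x^{-1}gy)\,dx\,dy.
\end{equation*}
If $\gamma\in\Lambda$ and $\Phi$ is nonzero at either $\gamma$ or $x^{-1}\gamma y$, then the values of $s$ at these two matrices differ by $O(\eps)$, and their first columns differ by $O(\eps|\gamma e_1|)$. Thus $\Phi(\gamma)-\widetilde\Phi(\gamma)$ vanishes unless $|s(\gamma)|\le2$ and $|\gamma e_1|\ll Y$. It is $O(\eps)$ unless $\gamma e_1$ is within $O(\eps Y)$ of the boundary of $\Omega$. Therefore
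\begin{equation}\label{smooth}
\sum_{\gamma\in\Lambda}\bigl|\Phi(\gamma)-\widetilde\Phi(\gamma)\bigr|\ll\eps Y^2+Y.
\end{equation}

For a coset $\mathcal C$ of $\Delta(km)$ in $\Lambda$ put $\Theta_{\mathcal C}(x)=\sum_{\gamma\in\mathcal C}\chi(\gamma^{-1}x)$. This function on $\Delta(km)\backslash\SL_2(\R)$ has integral $1$, and $S(\Theta_{\mathcal C})\ll\eps^{-A}$ for an absolute constant $A$. By unfolding and (\ref{mix}),
\begin{align*}
\sum_{\gamma\in\mathcal C}\widetilde\Phi(\gamma)&=\int\Phi(g)\int\Theta_{\mathcal C}(xg)\Theta_{\Delta(km)}(x)\,dx\,dg\\
&=V_{km}^{-1}\int\Phi(g)\,dg+O\bigl(\eps^{-2A}Y^{2-\nu}\bigr).
\end{align*}
There are $O(k^3)$ cosets, and $F(\gamma e_1)$ is constant on each of them. By (\ref{meanzero}) these constants sum to zero, so the main terms cancel. In view of (\ref{smooth}) our sum is $O(k^3\eps^{-2A}Y^{2-\nu}+\eps Y^2+Y)$. We finish by taking $\eps$ to be a small constant times a small negative power of $Y$.
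\end{proof}

Lemma \ref{count} involves an average over the denominator, whereas we need information about individual denominators. For a positive integer $n$ let
\begin{equation*}
\Sigma(n)=\sup_I\Bigl|\sum_{a/n\in I}F_{\mathcal O}(a,n)\Bigr|,
\end{equation*}
where $I$ runs over the real intervals of length at most $1$. We use the Farey dissection to write the denominator as a bilinear form. Bourgain and Kontorovich \cite{BK} used a related bilinear structure to show that suitable thin groups represent almost all admissible integers.

\begin{lemma}\label{disc}
With $\eta=\eta_0/240$ we have $\sum_{X/2<n\le X}\Sigma(n)\ll X^{2-2\eta}$.
\end{lemma}

\begin{proof}
We may assume that $X$ is large. Put
\begin{equation*}
K=X^{2\eta},\qquad H=\lfloor X^{1/2}K^{-2}\rfloor,\qquad Y=KX/H\asymp K^3X^{1/2}.
\end{equation*}
Fix $w\ge1$ such that $u^w\in\Delta$. Then $F_{\mathcal O}(a+wn,n)=F_{\mathcal O}(a,n)$, so we need only consider intervals $I\subseteq[0,w+1]$. The fractions with denominator at most $H$ cut $[0,w+1]$ into $O(H^2)$ open intervals $J=(b/c,b'/d)$, each of length at most $1/H$. Here
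\begin{equation*}
b'c-bd=1\quad\text{and}\quad\max\{c,d\}\le H<c+d,
\end{equation*}
and each pair $(c,d)$ occurs $w+1$ times. Let $\gamma_J=\left(\begin{smallmatrix}b'&b\\d&c\end{smallmatrix}\right)$. The integer vectors $(a,n)$ with $n>0$ and $a/n\in J$ are the vectors $\gamma_Jv$ with $v\in\N^2$. Thus
\begin{equation*}
S_J(n)=\sum_{a/n\in J}F_{\mathcal O}(a,n)=\sum_{\substack{v\in\N^2\\dv_1+cv_2=n}}F_{\mathcal O}(\gamma_Jv).
\end{equation*}
If $n>H$ then no reduced fraction $a/n$ is an endpoint of an interval $J$. Hence $\Sigma(n)\le\sum_J|S_J(n)|+O(n/H)$, and it is enough to prove that
\begin{equation}\label{goal}
\sum_J\sum_{n\le X}|S_J(n)|\ll X^2/K.
\end{equation}

Each $J$ contributes at most $X^2/(cd)$ to (\ref{goal}). If $c\le H/K$ then there are at most $c$ choices for $d$, and all of them exceed $H/2$. By symmetry, the intervals with $\min\{c,d\}\le H/K$ contribute $O(X^2/K)$. For the others we use Cauchy's inequality, and recall that $F_{\mathcal O}\circ\gamma_J$ is one of the finitely many functions $F_{\mathcal O'}$. The square of their contribution is $O(XH^2\max_{\mathcal O'}G_{\mathcal O'})$, where
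\begin{equation*}
G_{\mathcal O'}=\sum_{\substack{H/K<c,d\le H\\(c,d)=1}}\ \sum_{n\le X}\Bigl(\sum_{\substack{v\in\N^2\\dv_1+cv_2=n}}F_{\mathcal O'}(v)\Bigr)^2.
\end{equation*}
So (\ref{goal}) will follow from the bound $G_{\mathcal O'}\ll K^2X^2$.

On expanding the square we obtain pairs of vectors $v$ and $v'=v+k(c,-d)$ in $[1,Y]^2$, where $k$ is an integer and $|k|\le KY/H\ll K^6$. The terms with $k=0$ contribute at most $H^2Y^2=K^2X^2$. Now fix $v$ and $k\ne0$, and sum $F_{\mathcal O'}(v')$ over $(c,d)$. Apart from coprimality, the conditions on $(c,d)$ are linear inequalities, and they confine $v'$ to a convex subset of $[1,Y]^2$. We detect coprimality by the sum of $\mu(e)$ over common divisors $e$ of $c$ and $d$. The terms with $e>K^6$ contribute $O(H^2K^{-6})$. For $e\le K^6$ the divisibility condition says that $v'\equiv v\pmod{e|k|}$, and Lemma \ref{count} applies. These terms contribute
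\begin{equation*}
\ll\sum_{e\le K^6}(e|k|)^3Y^{2-\eta_0}\ll K^{42}Y^{2-\eta_0}.
\end{equation*}
Summing over the $O(K^6Y^2)$ choices of $v$ and $k$, we arrive at
\begin{equation*}
G_{\mathcal O'}\ll K^2X^2+K^{48}Y^{4-\eta_0}\ll K^2X^2+K^{60}X^{2-\eta_0/2}.
\end{equation*}
As $K^{60}=X^{\eta_0/2}$, this is the required bound.
\end{proof}

Let $\E(\mathcal O)$ be the set of positive integers $n$ such that $\Sigma(n)>n^{1-\eta}$. By Lemma \ref{disc},
\begin{equation}\label{exc}
\#\{n\in\E(\mathcal O):n\le X\}\ll X^{1-\eta}.
\end{equation}
If $\Delta$ contains a principal congruence subgroup, then $F_{\mathcal O}=0$ and $\E(\mathcal O)$ is empty. Let $\mathcal N(\mathcal O)$ be the set of positive integers $n\notin\E(\mathcal O)$ such that $(a_0,n)\in\mathcal O$ for some $a_0$. The group $\Lambda(m)$ is transitive on the primitive vectors in a residue class modulo $m$. So for such $n$ the set $\overline{\mathcal O}$ contains all primitive $(a,n)$ with $a\equiv a_0\pmod m$. By inclusion and exclusion over the primes that divide $n$ but not $m$, at least $|I|\phi(n)/m-O(n^{1/2})$ of these have $a/n\in I$. It follows that
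\begin{equation}\label{lower}
\#\{a:(a,n)\in\mathcal O\ \text{and}\ a/n\in I\}\ge\frac{|I|\phi(n)}{rm}-O(n^{1-\eta})
\end{equation}
for all $n$ in $\mathcal N(\mathcal O)$ and all intervals $I$ of length at most $1$.

\begin{theorem}\label{orbit}
Let $\psi:\mathcal N(\mathcal O)\to[0,\infty)$ be a bounded function such that $\sum_n\phi(n)\psi(n)/n$ diverges. Then for almost all real $\alpha$ there are infinitely many $(a,n)$ in $\mathcal O$ with $n\in\mathcal N(\mathcal O)$ and $|\alpha-a/n|<\psi(n)/n$.
\end{theorem}

\begin{proof}
We may assume that $\psi\le\frac12$, and we extend $\psi$ by zero to $\N$. Let $R_Q(\alpha)$ count the primitive solutions $(a,n)$ of the inequality with $1\le n\le Q$, and let $R_Q'(\alpha)$ count those that belong to $\mathcal O$. Put $\Psi(Q)=\sum_{n\le Q}2\phi(n)\psi(n)/n$. Aistleitner, Borda and Hauke \cite[Theorem 2]{ABH} proved that
\begin{equation}\label{abh}
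\int_0^1\bigl(R_Q(\alpha)-\Psi(Q)\bigr)^2\,d\alpha\ll\frac{\Psi(Q)^2}{\log\Psi(Q)}
\end{equation}
for every $\psi:\N\to[0,\frac12]$, provided that $\Psi(Q)\ge2$.

Let $Z$ be the set of $\alpha$ for which $R_Q'(\alpha)$ remains bounded as $Q\to\infty$, and let $I$ be an interval of length at most $1$. Since $R_Q'\le R_Q$, we have
\begin{equation*}
\frac{R_Q'}{\Psi(Q)}\le\min\Bigl\{1,\frac{R_Q'}{\Psi(Q)}\Bigr\}+\Bigl|\frac{R_Q}{\Psi(Q)}-1\Bigr|.
\end{equation*}
From (\ref{abh}) and the dominated convergence theorem we get
\begin{equation*}
\limsup_{Q\to\infty}\ \Psi(Q)^{-1}\int_IR_Q'(\alpha)\,d\alpha\le|I\setminus Z|.
\end{equation*}
On the other hand, we may apply (\ref{lower}) to the middle half of $I$. For all large $n$ in $\mathcal N(\mathcal O)$ it gives at least $|I|\phi(n)/(4rm)$ fractions, each of which contributes $2\psi(n)/n$ to the integral. Hence $|I\setminus Z|\ge|I|/(4rm)$. Thus $Z$ has no point of density, and so it has measure zero.
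\end{proof}

Theorem \ref{orbit} may be compared with a result of Fisher and Schmidt \cite{FS}. They determined how the convergents to almost every number are distributed among the cusps of a subgroup of finite index, when no restriction is placed on the denominators.

\section{Arithmetic Groups and Rosen Continued Fractions}

It remains to pass from a single orbit to an arbitrary arithmetic group, and to collect the consequences.

\begin{proof}[Proof of Theorem \ref{arith}]
Choose $g$ in $\SL_2(\R)$ so that $g\Gamma g^{-1}$ contains, with finite index, a group $\Delta$ of the kind considered in Section 4. If $\Gamma$ is a congruence group we take $\Delta=\pm\Lambda(k)$ for some $k$. Each vector in $g\Gamma e_1$ is fixed by a nontrivial unipotent element of $\Delta$, and is therefore a positive multiple of a primitive integer vector. After multiplying $g$ on the left by an element of $\Lambda$, we may assume that $g$ is upper triangular with positive diagonal. Then it acts on $\R$ as an affine map with some slope $A>0$.

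The set $g\Gamma e_1$ is a finite disjoint union of orbits of $\Delta$, and the $j$th of these is a positive multiple of an orbit $\mathcal O_j$ of primitive vectors. Hence there are positive constants $\kappa_j$ with the following property. The finite points $\beta$ of $\Gamma\infty$ correspond bijectively to the triples $(j,a,n)$ with $(a,n)\in\mathcal O_j$ and $n>0$, in such a way that
\begin{equation*}
g\beta=a/n\quad\text{and}\quad h(\beta)=\kappa_jn.
\end{equation*}
As $\beta$ runs over $[0,1)$, the point $g\beta$ runs over an interval of length $A$. So
\begin{equation}\label{compare}
\vp(q)\ll\sum_{(j,n)}\phi(n)\ll q,
\end{equation}
where the sum is over the pairs such that $\kappa_jn=q$ and $n$ is the second coordinate of a vector in $\mathcal O_j$. Let $\E$ consist of the heights that lie in one of the sets $\kappa_j\E(\mathcal O_j)$. Then (\ref{small}) follows from (\ref{exc}) and (\ref{compare}), and $\E$ is empty for a congruence group.

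Now let $\psi$ be as in the theorem. By (\ref{compare}) there is an index $j$ such that the function $n\mapsto A\psi(\kappa_jn)/\kappa_j$ on $\mathcal N(\mathcal O_j)$ satisfies the hypotheses of Theorem \ref{orbit}. For almost all $\alpha$ we obtain infinitely many points $\beta$ with $|g\alpha-g\beta|<A\psi(h(\beta))/h(\beta)$. Dividing by $A$ shows that $\alpha$ belongs to $W(\psi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (i). If $q\psi(q)$ is bounded, then (\ref{small}) shows that the part of (\ref{series}) with $q\in\E$ converges. So (ii) follows from Theorem \ref{arith}. To deduce (iii) from (ii), take $\psi(q)=1/q$ on $\qq$ and $\psi(q)=0$ elsewhere. Finally, Theorem \ref{nonarith} shows that (iii) implies (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{maximal}]
By a theorem of Helling \cite{He}, a maximal arithmetic lattice with cusps is conjugate to the normalizer of $\Gamma_0(k)$ for a squarefree integer $k$. It is therefore a congruence group, and Theorem \ref{arith} applies with $\E$ empty. The converse is contained in Theorem \ref{main}.
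\end{proof}

\begin{proof}[Proof of Corollary \ref{rosen}]
There are positive constants $\tau_1$ and $\tau_2$, depending on $m$, with the following properties (see \cite{RS} and \cite[Section 3]{Na}). If $p/q$ is in $G_m\infty$ and $|\alpha-p/q|<\tau_1q^{-2}$, then $p/q$ is a Rosen convergent to $\alpha$. Conversely, every Rosen convergent satisfies $|\alpha-p/q|<\tau_2q^{-2}$. Conjugation by $z\mapsto z/\lambda_m$ puts $G_m$ into our normal form and multiplies all denominators by $\lambda_m$. It is well known that $G_m$ is arithmetic precisely when $m$ is $3$, $4$ or $6$. In these cases the assertion follows from the first property and statement (ii) of Theorem \ref{main}. In all other cases the second property and Theorem \ref{nonarith} provide a counterexample.
\end{proof}

For arithmetic groups that are not congruence groups, Theorem \ref{arith} settles all functions with $\psi(q)\ll q^{-1+\eta/2}$. We have not been able to treat every bounded function. For that it would be enough to show that $\Sigma(n)=o(\phi(n))$ without exceptions. We expect this to be true, and so we propose the following extension of Corollary \ref{maximal}.

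\begin{conjecture}
For every arithmetic group $\Gamma$ the set $\E$ in Theorem {\rm\ref{arith}} may be taken to be empty.
\end{conjecture}

\end{document}
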